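\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ok}{$\omega$-categorical}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\C}{\mathcal{C}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Finitely many minimal reducts]{Finitely many minimal reducts of homogeneous structures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every countable homogeneous structure over a finite relational language has only finitely many minimal non-trivial reducts, and that each of its non-trivial reducts lies above one of them. Equivalently, its automorphism group is contained in only finitely many maximal-closed subgroups of the symmetric group, and each proper closed overgroup is contained in one of these. The reason is that the proper closed overgroups have bounded degree of transitivity. No Ramsey or stability-theoretic hypothesis is made on the structure.
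\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be a structure on a countably infinite set $\Omega$. A \emph{reduct} of $\Delta$ is a structure on $\Omega$ whose relations are first-order definable in $\Delta$ without parameters. We identify two reducts if each is a reduct of the other, and put $\Gamma\le\Gamma'$ if $\Gamma$ is a reduct of $\Gamma'$. This makes the reducts of $\Delta$ into a lattice. Its least element is the pure set, called the \emph{trivial} reduct, and its \emph{atoms} are the minimal non-trivial reducts.

We call $\Delta$ \emph{finitely homogeneous} if its language is finite and relational, and all its finite partial isomorphisms extend to automorphisms. Such a structure is \ok. Hence $\Gamma\mapsto\aut(\Gamma)$ is an order-reversing bijection from its reducts to the closed groups between $\aut(\Delta)$ and $\sym(\Omega)$; see \cite{Hodges}. The atoms correspond to the overgroups which are \emph{maximal-closed}, that is, maximal among the proper closed subgroups of $\sym(\Omega)$. A group is \emph{highly transitive} if it is $n$-transitive for every $n$. The only closed highly transitive group on $\Omega$ is $\sym(\Omega)$.

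In 1991 Thomas \cite{thomas1} conjectured that the lattice of reducts of a finitely homogeneous structure is finite. The lattice has been computed for the rational order \cite{cam}, also with a constant \cite{JZ}, for the random graph and the random hypergraphs \cite{thomas1,thomas2}, the random partial order \cite{poset}, the random ordered graph \cite{r42} and the Henson digraphs \cite{AK}, among others. Many of these computations use the method of canonical functions \cite{BP}, which requires a Ramsey expansion of the structure. Finiteness has also been proved for whole classes with few orbits, where a structure theory is available \cite{BB,bodor1,bodor2}. In the other direction, Bodor, Cameron and Szab\'o \cite{BCS} showed that function symbols cannot be allowed: a pointed vector space over a finite field has an infinite descending chain of reducts.

Much less has been proved about an arbitrary finitely homogeneous structure. Bodirsky, Pinsker and Pongr\'acz \cite{r42} pointed out that even the finiteness of the number of atoms was unknown, and the problem is repeated in \cite{BCS}. It is not evident that atoms exist at all, since an ascending chain of proper closed groups might have dense union. This is related to a question of Macpherson and Neumann \cite[Question 7.7]{MN}, taken up in \cite[Question 5.9]{BM}: does every proper closed subgroup of $\sym(\Omega)$ lie in a maximal-closed one? For examples of maximal-closed groups see \cite{AK,BM,KS}.

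Here we solve the problem on atoms in full. We show that for every finitely homogeneous $\Delta$ there is an integer $n$ such that $\sym(\Omega)$ is the only $n$-transitive closed overgroup of $\aut(\Delta)$ (Theorem~\ref{bounded}). It follows that the lattice of reducts has finitely many atoms, and that every non-trivial reduct lies above an atom (Corollary~\ref{atoms}). In particular, the question of Macpherson and Neumann has a positive answer for all closed groups containing $\aut(\Delta)$. The same holds for every infinite structure interpretable in $\Delta$. These results concern the bottom of the lattice. We do not bound the total number of reducts, or the number of minimal closed overgroups.

The idea is as follows. Given a very transitive overgroup $G$ which is not highly transitive, take the largest $d$ such that one $G$-invariant relation codes all $d$-partite hypergraphs, with single points as vertices. By the maximality of $d$, the edges must be detectable from the vertices alone. But transitivity lets us move a large finite set of vertices into an indiscernible sequence, where nothing can be detected. Because the language is finite, the resulting configuration follows one of finitely many rules, and so it can be stretched to any size, far beyond the degree of transitivity. This gives a contradiction.

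Section~\ref{arrays} adapts known tools. Our arrays are generalized indiscernibles in the sense of \cite{scow}. The use of partite hypergraphs as index structures, and the argument which removes parameters one at a time, come from the work of Chernikov, Palac\'in and Takeuchi \cite{CPT} on $n$-dependence; see also \cite{CH}. The condition in Definition~\ref{governed} is a form of Walsberg's trace definability \cite{wals}. The new step is the construction in Section~\ref{construction}. We quote two theorems without proof: the structural Ramsey theorem and the classification of strictly minimal sets.

\section{Arrays}\label{arrays}

Fix a countably infinite set $\Omega$, integers $k\ge2$ and $r\ge1$, and a colouring $\chi\colon\Omega^k\to\{1,\dots,r\}$.

\begin{definition}\label{governed}
A group $G\le\sym(\Omega)$ is \emph{governed by $\chi$} if two tuples $(a_1,\dots,a_t)$ and $(b_1,\dots,b_t)$, each with distinct entries, lie in the same $G$-orbit whenever
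\[
\chi(a_{i_1},\dots,a_{i_k})=\chi(b_{i_1},\dots,b_{i_k})\quad\text{for all }i_1,\dots,i_k\in\{1,\dots,t\}.
\]
\end{definition}

For example, let $\Delta$ be finitely homogeneous with relations of arity at most $k$, and let $\chi$ record the isomorphism type of a $k$-tuple. Then every overgroup of $\aut(\Delta)$ is governed by $\chi$. Note that $G$ is not required to preserve $\chi$.

In this section $G$ is any group governed by $\chi$. An orbit on $\Omega^t$ is determined by the equalities and the colours within any one of its members. So $G$ has at most $t^t\,r^{t^k}$ orbits on $\Omega^t$.

\begin{definition}
Let $d\ge1$. A \emph{$d$-graph} is a finite linearly ordered set $J$, divided into consecutive, possibly empty, intervals $J^1<\dots<J^d$, together with a set $E(J)\subseteq J^1\times\dots\times J^d$. The intervals are its \emph{parts}, the elements of their product are its \emph{transversals}, and the elements of $E(J)$ are its \emph{edges}. Embeddings preserve the order, the parts, the edges and the non-edges. The \emph{type} of a tuple of vertices is its isomorphism type.

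A \emph{frame} is a $d$-graph $K$ with a distinguished transversal $u=(u_1,\dots,u_d)$ which is not an edge. We write $K^\circ$ for the set of the remaining vertices, and $K^+$ for the $d$-graph obtained by making $u$ an edge. Embeddings of frames must respect $u$. A \emph{tuple of the frame} is a tuple $w$ from $K^\circ$, and its type is the type of $(w,u)$.
\end{definition}

Given a frame $K$ and a $d$-graph $J$, we define a $d$-graph $K[J]$ on the disjoint union $K^\circ\cup J$ by putting the interval $J^i$ in the place of $u_i$, for each $i$. A transversal inside $J$ is an edge if it is an edge of $J$. Any other transversal is an edge if it turns into an edge of $K$ when each entry lying in some $J^i$ is replaced by $u_i$. Embeddings $K\to K'$ and $J\to J'$ induce an embedding $K[J]\to K'[J']$. Moreover, for every transversal $v$ of $J$,
\begin{equation}\label{substitution}
K^\circ\text{ and }v\text{ span a copy of }
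\begin{cases}K^+&\text{if }v\in E(J),\\ K&\text{if }v\notin E(J).\end{cases}
\end{equation}

\begin{lemma}\label{ramsey}
Let $\C$ be the class of $d$-graphs or the class of frames, for a fixed $d$.
\begin{enumerate}
\item[(a)] Any finitely many members of $\C$ embed in a single member of $\C$.
\item[(b)] Given $B\in\C$ and integers $t,R$, there is $C\in\C$ with the following property. For every colouring of the tuples of $C$ of length at most $t$ with $R$ colours, there is a copy of $B$ in $C$ in which tuples of the same type have the same colour.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take the disjoint union, with the distinguished transversals identified in the case of frames, and extend the order within each part.

Statement (b) holds for the class of all finite linearly ordered structures over a finite relational language. This is the theorem of Ne\v{s}et\v{r}il and R\"odl \cite{NR} and of Abramson and Harrington \cite{AH}, applied once for each type of tuple. We view the members of $\C$ as such structures. A $d$-graph has $d$ unary \emph{block} predicates for its parts. A frame $K$ is a structure on $K^\circ$ with $2d$ block predicates, for the portions of $K^i$ on the two sides of $u_i$. For each non-empty $I\subseteq\{1,\dots,d\}$ it also has a relation recording which tuples from $\prod_{i\in I}(K^i\setminus\{u_i\})$ form an edge with the $u_j$, $j\notin I$.

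In both cases $\C$ is defined by two conditions. The blocks partition the domain into intervals occurring in a prescribed order, and each relation holds only for tuples whose entries lie in prescribed blocks. Take the structure which the theorem provides for $B$. Discard the vertices which do not lie in exactly one block, and remove from the relations all tuples violating the second condition. Then put the blocks in the prescribed order, keeping the order inside each block. The result lies in $\C$, and every copy of $B$ in the original structure is still a copy of $B$. So it satisfies (b).
\end{proof}

\begin{definition}
Let $Q\subseteq\Omega^{d+\ell}$ be a $G$-invariant relation, $J$ a $d$-graph, $f\colon J\to\Omega$ an injection and $c\in\Omega^\ell$. The pair $(f,c)$ \emph{codes $J$ via $Q$} if, for every transversal $v$ of $J$,
\[
Q(f(v),c)\iff v\in E(J).
\]
We say that \emph{$G$ codes $d$-graphs} if there is a single invariant relation $Q$ via which every $d$-graph is coded by some pair.
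\end{definition}

The number $\ell$ of parameters is unrestricted. It will be essential, however, that each vertex is represented by a single point of $\Omega$.

\begin{lemma}\label{dimension}
\begin{enumerate}
\item[(a)] If $G$ codes $d$-graphs, then $d\le k$.
\item[(b)] If $G$ is $4$-transitive and does not code $1$-graphs, then $G$ is highly transitive.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On $d$ parts of size $m$ there are $2^{m^d}$ possible edge sets. Pairs which code different edge sets via $Q$ give different orbits on $\Omega^{dm+\ell}$, and the number of these orbits is $2^{O(m^k)}$.

(b) Let $\Gamma$ be the structure on $\Omega$ carrying all $G$-invariant relations. It is \ok, and $\aut(\Gamma)$ has the same orbits on tuples as $G$. An infinite, co-infinite subset of $\Omega$ definable with parameters would allow us to code every $1$-graph. So $\Gamma$ is strongly minimal. By $2$-transitivity it has no non-trivial $\emptyset$-definable equivalence relation; that is, it is strictly minimal.

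We use the classification due to Zil'ber and to Cherlin, Harrington and Lachlan \cite{CHL}; see also \cite{evans}. It says that an \ok\ strictly minimal set is either a pure set or, with respect to algebraic closure, an infinite-dimensional affine or projective space over a finite field. These spaces contain both dependent and independent sets of four points, which is impossible when $G$ is $4$-transitive. Hence $\Gamma$ is a pure set.
\end{proof}

The group $G$ acts on pairs $(f,c)$ by acting on the values of $f$ and on the entries of $c$.

\begin{definition}
An \emph{array of $d$-graphs with $\ell$ parameters} is a rule $p$ which assigns to each $d$-graph $J$ a $G$-orbit $p(J)$ of pairs $(f,c)$, where $f\colon J\to\Omega$ is injective and $c\in\Omega^\ell$, such that
\[
(f,c)\in p(J')\ \Longrightarrow\ (f\circ e,c)\in p(J)
\]
for every embedding $e\colon J\to J'$. The array is \emph{blind} if $p(J)$ depends only on the ordered set $J$ and its parts, and not on its edges. For $0\le i\le\ell$, we write $p_i$ for the array obtained by keeping only the first $i$ parameters.
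\end{definition}

\begin{lemma}\label{modelling}
Suppose that each $d$-graph $J$ is coded via $Q\subseteq\Omega^{d+\ell}$ by a pair $(f_J,c_J)$. Then there is an array $p$ with $\ell$ parameters such that each orbit $p(J)$ contains $(f_C\circ e,c_C)$ for some embedding $e\colon J\to C$ into some $d$-graph $C$. This array is not blind.
\end{lemma}

\begin{proof}
For each $J$ there are only finitely many possible orbits. By compactness it is therefore enough to define $p$ on a finite family of $d$-graphs. Embed the family in one $d$-graph $B$. Let $C$ be given by Lemma~\ref{ramsey}(b), with $t=|B|$ and with $R$ the number of orbits on tuples of length at most $t+\ell$. Colour a tuple $w$ of $C$ by the orbit of $(f_C(w),c_C)$, and take a copy of $B$ as in that lemma. For $J$ in the family, the orbit of $(f_C\circ e,c_C)$ is the same for all embeddings $e$ of $J$ into this copy. Let $p(J)$ be this orbit. These choices are compatible with embeddings between members of the family.

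Every pair in $p(J)$ codes $J$ via $Q$, so $p$ is not blind.
\end{proof}

Conversely, an array which is not blind gives a coding, in which the vertices of a frame serve as additional parameters.

\begin{lemma}\label{switch}
Let $p$ be an array of $d$-graphs which is not blind. Then there are a frame $K$ and a $G$-invariant relation $Q$ such that, for every $d$-graph $J$, every $(f,c)\in p(K[J])$ and every transversal $v$ of $J$,
\[
Q\bigl(f(v),f(K^\circ),c\bigr)\iff v\in E(J).
\]
Here $K^\circ$ is listed in increasing order.
\end{lemma}

\begin{proof}
Two $d$-graphs which differ only in their edges are assigned different orbits. Passing from one to the other by changing one edge at a time, we find a frame $K$ with $p(K)\ne p(K^+)$. Let
\[
Q=\bigl\{(f(u),f(K^\circ),c)\mid (f,c)\in p(K^+)\bigr\}.
\]
Distinct orbits are disjoint, so the statement follows from \eqref{substitution}.
\end{proof}

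The next proposition says that, in the top dimension, parameters are of no help in detecting edges.

\begin{proposition}\label{removal}
Suppose that $G$ does not code $(d+1)$-graphs. If $p$ is an array of $d$-graphs and $p_0$ is blind, then $p$ is blind.
\end{proposition}

\begin{proof}
Otherwise let $i\ge1$ be least such that $p_i$ is not blind, and let $K$ and $Q$ be given by Lemma~\ref{switch} for $p_i$. We show how to code an arbitrary $(d+1)$-graph $L$.

Add vertices to the first $d$ parts of $L$, obtaining an ordered set $V=V^1\cup\dots\cup V^d$ with at least $|L|$ transversals outside $L^1\times\dots\times L^d$. For a set $E$ of transversals of $V$, let $V_E$ be the $d$-graph with edge set $E$. The $d$-graphs $K[V_E]$ differ only in their edges. Since $p_{i-1}$ is blind, it assigns the same orbit to all of them. Fix a pair $(f,c)$ in this orbit. For each $E$ there is then a point $z_E\in\Omega$ such that $(f,(c,z_E))\in p_i(K[V_E])$, and so
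\[
Q\bigl(f(v),f(K^\circ),c,z_E\bigr)\iff v\in E
\]
for all transversals $v$ of $V$. In particular, different sets $E$ give different points $z_E$.

Map the first $d$ parts of $L$ into $\Omega$ by $f$. For each $w\in L^{d+1}$ there are at least $2^{|L|}>|L|$ sets $E$ with
\[
E\cap(L^1\times\dots\times L^d)=\{v\mid (v,w)\in E(L)\}.
\]
So, treating the vertices $w$ one at a time, we can send $w$ to a point $z_E$, for such an $E$, which has not been used before. The resulting injection, with parameters $(f(K^\circ),c)$, codes $L$ via the relation obtained from $Q$ by moving its last coordinate to position $d+1$. This relation does not depend on $L$. Thus $G$ codes $(d+1)$-graphs, a contradiction.
\end{proof}

\section{The construction}\label{construction}

Fix $d$ with $1\le d\le k$. We shall show that a sufficiently transitive group cannot satisfy the conclusion of Proposition~\ref{removal} unless all its arrays of $d$-graphs are blind. The frame supplied by Lemma~\ref{switch} depends on the group and may be arbitrarily large, so we need a bound which does not involve it. The following definitions refer only to $\chi$ and $d$.

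\begin{definition}
Let $K$ be a frame, $J$ a $d$-graph and $w$ a $k$-tuple of vertices of $K[J]$. The \emph{shape} of $w$ consists of
\begin{enumerate}
\item[--] the set of positions at which $w$ has an entry from $K^\circ$;
\item[--] the type, in the frame $K$, of the tuple formed by these entries;
\item[--] the type, in $J$, of the tuple formed by the other entries.
\end{enumerate}
A \emph{scheme} is a map $\sigma$ from the set of all shapes to $\{1,\dots,r\}$. A \emph{realization} of $\sigma$ on $(K,J)$ is an injection $h\colon K[J]\to\Omega$ such that $\chi(h(w))$ is the value of $\sigma$ at the shape of $w$, for every $k$-tuple $w$. A scheme is \emph{consistent} if it has a realization on every pair $(K,J)$.
\end{definition}

The number $s$ of shapes is finite, and hence so is the number of schemes.

\begin{lemma}\label{test}
There are a frame $K_0$ and a $d$-graph $J_0$ such that
\begin{enumerate}
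\item[(a)] every type of a tuple of length at most $k$ in a frame occurs in $K_0$, and every type of such a tuple in a $d$-graph occurs in $J_0$;
\item[(b)] every scheme which has a realization on $(K_0,J_0)$ is consistent.
\end{enumerate}
\end{lemma}

\begin{proof}
For each of the finitely many inconsistent schemes choose a pair on which it has no realization. By Lemma~\ref{ramsey}(a) we can choose $K_0$ and $J_0$ containing all these frames and $d$-graphs, and satisfying (a). A realization on $(K_0,J_0)$ restricts to a realization on each of the chosen pairs, which gives (b).
\end{proof}

By (a), every shape occurs in $K_0[J_0]$. As $d\le k$, it also follows that $J_0$ has both an edge and a transversal which is not an edge.

Let $J_1$ be a $d$-graph given by Lemma~\ref{ramsey}(b) for $B=J_0$, $t=k$ and $R=r^s$, and put
\[
n_d=|J_1|.
\]
This number depends only on $\chi$ and $d$. Finally, by Ramsey's theorem we can fix an infinite sequence $a_1,a_2,\dots$ of distinct elements of $\Omega$ such that $\chi(a_{i_1},\dots,a_{i_k})$ depends only on the relative order of the indices $i_1,\dots,i_k$, equalities included.

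\begin{proposition}\label{stretch}
Let $G$ be an $n_d$-transitive group governed by $\chi$. Suppose that $G$ has an array $p$ of $d$-graphs, without parameters, which is not blind. Then $G$ has an array $q$ of $d$-graphs such that $q_0$ is blind but $q$ is not.
\end{proposition}

\begin{proof}
Let $K$ and $Q$ be given by Lemma~\ref{switch} for $p$, and let $K_1$ be a frame containing both $K$ and $K_0$. We first find a consistent scheme, and then use it to build $q$.

Let $K_2$ be a frame, large in a sense to be specified. The orbit $p(K_2[J_1])$ consists of injections, and $G$ is $|J_1|$-transitive. So this orbit contains a map $h$ which sends the vertices of $J_1$, in increasing order, to $a_1,\dots,a_{n_d}$.

Let $x$ be a tuple of the frame $K_2$, of length at most $k$. Label $x$ with the function which records, for each way of extending $x$ to a $k$-tuple $w$ by inserting entries from $J_1$, the colour $\chi(h(w))$. The number of possible labels is bounded in terms of $k$, $r$ and $|J_1|$. By Lemma~\ref{ramsey}(b), we may therefore choose $K_2$ in advance so that it contains a copy of $K_1$ in which tuples of the same type have the same label. Restrict $h$ to $K_1[J_1]$ accordingly. Note that $J_1$ has been kept whole.

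For a $k$-tuple $w$ of $K_1[J_1]$, the colour $\chi(h(w))$ now depends only on the first two items of the shape of $w$ and on the tuple $y$ formed by its entries from $J_1$. Label each tuple $y$ of $J_1$, of length at most $k$, with the resulting function of these two items. Its domain has at most $s$ elements, so for each length of $y$ there are at most $r^s$ labels. This bound does not depend on $K$. By the choice of $J_1$, there is a copy of $J_0$ in $J_1$ in which tuples of the same type have the same label. Restrict $h$ to $K_1[J_0]$ accordingly.

Now $\chi(h(w))$ depends only on the shape of $w$. So $h$ is a realization of a scheme $\sigma$ on $(K_1,J_0)$. As $K_1$ contains $K_0$, Lemma~\ref{test} shows that $\sigma$ is consistent. The restriction of $h$ to $K[J_0]$ lies in $p(K[J_0])$, and therefore
\begin{equation}\label{small}
Q\bigl(h(v_0),h(K^\circ)\bigr)\iff v_0\in E(J_0)
\end{equation}
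for every transversal $v_0$ of $J_0$.

For an arbitrary $d$-graph $J$, let $h_J$ be a realization of $\sigma$ on $(K,J)$. We claim that
\begin{enumerate}
\item[(i)] the pair $(h_J|_J,\,h_J(K^\circ))$ codes $J$ via $Q$;
\item[(ii)] if $w_1<\dots<w_m$ are vertices of $J$, then $(h_J(w_1),\dots,h_J(w_m))$ lies in the $G$-orbit of $(a_1,\dots,a_m)$.
\end{enumerate}

For (i), let $v$ be a transversal of $J$. Choose a transversal $v_0$ of $J_0$ which is an edge if and only if $v$ is. Then $v$ and $v_0$ have the same type, so corresponding $k$-tuples from $(v,K^\circ)$ and $(v_0,K^\circ)$ have the same shape. Both $h_J$ and $h$ realize $\sigma$, and $G$ is governed by $\chi$. Hence $(h_J(v),h_J(K^\circ))$ and $(h(v_0),h(K^\circ))$ lie in the same $G$-orbit, and (i) follows from \eqref{small}.

For (ii), every $k$-tuple of $J$ has the same type as some $k$-tuple of $J_0$, and $h$ maps $J_0$ increasingly into the sequence $a_1,a_2,\dots$. Hence
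\[
\chi\bigl(h_J(w_{i_1}),\dots,h_J(w_{i_k})\bigr)=\chi(a_{i_1},\dots,a_{i_k})
\]
for all $i_1,\dots,i_k\le m$. Again $G$ is governed by $\chi$, so (ii) follows. There is no restriction on $m$ here, although $G$ is only assumed to be $n_d$-transitive.

Apply Lemma~\ref{modelling} to the pairs in (i). It gives an array $q$, with $|K^\circ|$ parameters, which is not blind. By (ii), $q_0(J)$ is the orbit of the map which sends the vertices of $J$, in increasing order, to $a_1,\dots,a_{|J|}$. So $q_0$ is blind.
\end{proof}

\begin{theorem}\label{main}
For every colouring $\chi$ of $\Omega^k$ with finitely many colours there is an integer $n$ such that every $n$-transitive group governed by $\chi$ is highly transitive.
\end{theorem}

\begin{proof}
Let $n=\max(4,n_1,\dots,n_k)$, and suppose that $G$ is governed by $\chi$ and is $n$-transitive, but not highly transitive. By Lemma~\ref{dimension} there is a largest $d$ such that $G$ codes $d$-graphs, and $1\le d\le k$. Lemma~\ref{modelling} gives an array $p$ of $d$-graphs which is not blind. By Proposition~\ref{removal}, $p_0$ is not blind either. Applying Proposition~\ref{stretch} to $p_0$, we obtain an array $q$ of $d$-graphs such that $q_0$ is blind and $q$ is not. This contradicts Proposition~\ref{removal}.
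\end{proof}

\section{Corollaries}

In this section $\Gamma$ is a structure on an infinite set $\Omega$ which is interpretable, possibly with parameters, in a finitely homogeneous structure $\Delta$. In particular $\Gamma$ is \ok. The main case is $\Gamma=\Delta$.

\begin{theorem}\label{bounded}
There is an integer $n$ such that the only $n$-transitive closed overgroup of $\aut(\Gamma)$ is $\sym(\Omega)$.
\end{theorem}

\begin{proof}
Let $k\ge2$ bound the arities of the relations of $\Delta$, and let $c$ be the tuple of parameters of the interpretation. Each $a\in\Omega$ is an equivalence class of tuples from $\Delta$, of a fixed length; choose a representative $\hat a$. Let $\chi(a_1,\dots,a_k)$ be the isomorphism type of $(\hat a_1,\dots,\hat a_k,c)$ in $\Delta$. This takes finitely many values.

Suppose that $(a_1,\dots,a_t)$ and $(b_1,\dots,b_t)$ have the same colours, as in Definition~\ref{governed}. Each atomic formula involves at most $k$ of the representatives, so $(\hat a_1,\dots,\hat a_t,c)$ and $(\hat b_1,\dots,\hat b_t,c)$ are isomorphic. By homogeneity an automorphism of $\Delta$ maps the first tuple to the second. It fixes $c$, and so induces an automorphism of $\Gamma$ taking each $a_i$ to $b_i$. Thus $\aut(\Gamma)$ and all its overgroups are governed by $\chi$, and Theorem~\ref{main} applies.
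\end{proof}

\begin{corollary}\label{atoms}
The lattice of reducts of $\Gamma$ has finitely many atoms, and every non-trivial reduct lies above an atom.
\end{corollary}

\begin{proof}
Take $n$ from Theorem~\ref{bounded}. Consider the reducts $(\Omega,R)$, where $R$ is a non-empty proper subset of the set of $n$-tuples of distinct elements, definable in $\Gamma$ without parameters. They are non-trivial, and by $\omega$-categoricity they form a finite set $\mathcal A$. If $\Gamma'$ is any non-trivial reduct, then $\aut(\Gamma')$ is not $n$-transitive. Any of its orbits on $n$-tuples of distinct elements gives a member of $\mathcal A$ below $\Gamma'$. It follows that the atoms are exactly the minimal members of $\mathcal A$, and that one of them lies below $\Gamma'$.
\end{proof}

\begin{corollary}\label{maximal}
Only finitely many maximal-closed subgroups of $\sym(\Omega)$ contain $\aut(\Gamma)$, and every proper closed overgroup of $\aut(\Gamma)$ is contained in one of them. The union of a chain of proper closed overgroups of $\aut(\Gamma)$ is never dense in $\sym(\Omega)$.
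\end{corollary}

\begin{proof}
The first sentence is Corollary~\ref{atoms}, translated into groups. For the second, each member of the chain lies in one of the finitely many maximal-closed overgroups. One of these contains a cofinal part of the chain, and hence its union.
\end{proof}

So although infinite descending chains of reducts, such as the one in \cite{BCS}, are not excluded by our results, no such chain in $\Gamma$ can descend to the pure set.

\begin{remark}
For finitely bounded $\Delta$ and $\Gamma=\Delta$, the bound $n$ is effective. Suppose that a finite structure embeds in $\Delta$ whenever all its substructures with at most $b$ points do, where $b\ge k$. Choose $K_0$ and $J_0$ in which all types of tuples of length at most $b$ occur. A scheme realized on $(K_0,J_0)$ prescribes, on any $K[J]$, a structure whose substructures with at most $b$ points embed in $\Delta$. Hence the scheme is consistent. So $n$ can be computed from $b$ and the language. We do not know whether, in general, $n$ can be bounded in terms of the language alone.
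\end{remark}

\begin{remark}
There is no bound valid for all languages, since the random $m$-uniform hypergraph has an $(m-1)$-transitive automorphism group. For the same reason, $\omega$-categoricity alone is not enough for Corollary~\ref{atoms}. Consider the generic structure carrying one $m$-uniform hypergraph for each $m\ge2$, which is homogeneous and \ok. Applying Corollary~\ref{atoms} to its $m$-uniform part gives an atom whose group is $(m-1)$-transitive. The group of an atom is not highly transitive, so this structure has infinitely many minimal non-trivial reducts.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AH}
F. G. Abramson and L. A. Harrington,
\emph{Models without indiscernibles},
Journal of Symbolic Logic \textbf{43} (1978), 572--600.

\bibitem{AK}
L. Agarwal and M. Kompatscher,
\emph{$2^{\aleph_0}$ pairwise nonisomorphic maximal-closed subgroups of $\sym(\mathbb N)$ via the classification of the reducts of the Henson digraphs},
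Journal of Symbolic Logic \textbf{83} (2018), 395--415.

\bibitem{BB}
M. Bodirsky and B. Bodor,
\emph{Structures with small orbit growth},
arXiv:1810.05657.

\bibitem{BM}
M. Bodirsky and D. Macpherson,
\emph{Reducts of structures and maximal-closed permutation groups},
Journal of Symbolic Logic \textbf{81} (2016), 1087--1114.

\bibitem{BP}
M. Bodirsky and M. Pinsker,
\emph{Reducts of Ramsey structures},
Model Theoretic Methods in Finite Combinatorics, Contemporary Mathematics \textbf{558}, American Mathematical Society (2011), 489--519.

\bibitem{r42}
M. Bodirsky, M. Pinsker and A. Pongr\'acz,
\emph{The 42 reducts of the random ordered graph},
Proceedings of the London Mathematical Society \textbf{111} (2015), 591--632.

\bibitem{bodor1}
B. Bodor,
\emph{Classification of $\omega$-categorical monadically stable structures},
arXiv:2011.08793.

\bibitem{bodor2}
B. Bodor,
\emph{Structures with not too fast unlabelled growth},
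arXiv:2507.16985.

\bibitem{BCS}
B. Bodor, P. J. Cameron and Cs. Szab\'o,
\emph{Infinitely many reducts of homogeneous structures},
arXiv:1609.07694.

\bibitem{cam}
P. J. Cameron,
\emph{Transitivity of permutation groups on unordered sets},
Mathematische Zeitschrift \textbf{148} (1976), 127--139.

\bibitem{CHL}
G. Cherlin, L. Harrington and A. H. Lachlan,
\emph{$\aleph_0$-categorical, $\aleph_0$-stable structures},
Annals of Pure and Applied Logic \textbf{28} (1985), 103--135.

\bibitem{CH}
A. Chernikov and N. Hempel,
\emph{On $n$-dependent groups and fields II},
Forum of Mathematics, Sigma \textbf{9} (2021), e38.

\bibitem{CPT}
A. Chernikov, D. Palac\'in and K. Takeuchi,
\emph{On $n$-dependence},
Notre Dame Journal of Formal Logic \textbf{60} (2019), 195--214.

\bibitem{evans}
D. M. Evans,
\emph{Homogeneous geometries},
Proceedings of the London Mathematical Society \textbf{52} (1986), 305--327.

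\bibitem{Hodges}
W. Hodges,
\emph{Model theory},
Cambridge University Press, Cambridge, 1993.

\bibitem{JZ}
M. Junker and M. Ziegler,
\emph{The 116 reducts of $(\mathbb Q,<,a)$},
Journal of Symbolic Logic \textbf{73} (2008), 861--884.

\bibitem{KS}
I. Kaplan and P. Simon,
\emph{The affine and projective groups are maximal},
Transactions of the American Mathematical Society \textbf{368} (2016), 5229--5245.

\bibitem{MN}
H. D. Macpherson and P. M. Neumann,
\emph{Subgroups of infinite symmetric groups},
Journal of the London Mathematical Society \textbf{42} (1990), 64--84.

\bibitem{NR}
J. Ne\v{s}et\v{r}il and V. R\"odl,
\emph{Partitions of finite relational and set systems},
Journal of Combinatorial Theory, Series A \textbf{22} (1977), 289--312.

\bibitem{poset}
P. P. Pach, M. Pinsker, G. Pluh\'ar, A. Pongr\'acz and Cs. Szab\'o,
\emph{Reducts of the random partial order},
Advances in Mathematics \textbf{267} (2014), 94--120.

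\bibitem{scow}
L. Scow,
\emph{Indiscernibles, EM-types, and Ramsey classes of trees},
Notre Dame Journal of Formal Logic \textbf{56} (2015), 429--447.

\bibitem{thomas1}
S. Thomas,
\emph{Reducts of the random graph},
Journal of Symbolic Logic \textbf{56} (1991), 176--181.

\bibitem{thomas2}
S. Thomas,
\emph{Reducts of random hypergraphs},
Annals of Pure and Applied Logic \textbf{80} (1996), 165--193.

\bibitem{wals}
E. Walsberg,
\emph{Trace definability I: preservation and characterizations},
arXiv:2504.05566.

\end{thebibliography}
\end{document}
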